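\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\def\Aut{{\rm Aut}}\def\SAut{{\rm SAut}}\def\Out{{\rm Out}}
\def\SL{{\rm SL}}\def\GL{{\rm GL}}\def\Z{{\mathbb Z}}\def\FF{{\mathbb F}}
\def\KK{{\mathcal K}}\def\EE{{\mathcal E}}\def\DD{{\mathcal D}}
\def\w{{\bf w}}\def\x{{\bf x}}
\def\head#1{\bigskip\noindent{\bf #1}}
\def\para{\bigskip\noindent}

\begin{document}

\title{\bf Small index subgroups of the automorphism group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that every subgroup of $\Aut(F_n)$ of index at most $2^{\lfloor n/1000\rfloor^2}$ is a congruence subgroup. We deduce that, for large $n$, the least index of a proper subgroup of $\SAut(F_n)$ is $2^n-1$.
\end{abstract}

\para
Let $F=F_n$ be the free group of rank $n$, and let $\SAut(F)$ be the index two subgroup of $\Aut(F)$ that acts with determinant $1$ on the abelianization. A {\it congruence subgroup} of $\Aut(F)$ is a subgroup containing the kernel of $\Aut(F)\to\Aut(F/K)$ for some characteristic subgroup $K$ of finite index. The congruence subgroup problem asks whether all finite index subgroups are of this kind. The answer is positive for $n=2$, by a theorem of Asada \cite{Asada} (see also \cite{BER,BL}), and is unknown for every $n\ge3$.

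\para
One may begin with the subgroups of small index. For the mapping class group of a closed surface of genus $g\ge3$, Paris \cite{Paris} showed that a proper subgroup has index greater than $4g+4$. Berrick, Gebhardt and Paris \cite{BGP} then determined the subgroups of the two smallest indices, $2^{g-1}(2^g\pm1)$. For $\SAut(F_n)$ even the smallest index has remained undetermined. Baumeister, Kielak and Pierro \cite{BKP} obtained a lower bound that is exponential in $n$, but it does not reach the index $2^n-1$ given by the action on $\FF_2^n\setminus\{0\}$. We solve the congruence subgroup problem in a range that extends far beyond this value.

\head{Theorem 1.} {\it Every subgroup of $\Aut(F_n)$ of index at most $2^{\lfloor n/1000\rfloor^2}$ is a congruence subgroup.}

\para
The proof passes through a description of these subgroups. We call the elements of a basis of $F$ {\it letters}. If $y$ is a letter and $u$ is a word in the other letters, the {\it transvection} of $y$ with {\it multiplier} $u$ sends $y$ to $yu$ and fixes the other letters.

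\head{Theorem 2.} {\it Let $\ell\ge1$ be an integer, let $n\ge1000\ell$, and let $H\le\Aut(F_n)$ have index at most $2^{\ell^2}$. Then $F$ has a normal subgroup $R$ of index at most $2^\ell$ with the following properties.
\begin{enumerate}
\item $H$ preserves $R$.
\item $H$ contains every transvection, in every basis, whose multiplier lies in $[R,R]$.
\item There is a basis $x_1,\dots,x_m,y_1,\dots,y_k$ with $m\le26\ell$ such that the $x_i$ generate $F/R$, the $y_j$ lie in $R$, and $H$ contains every transvection of a $y_j$ whose multiplier lies in $R$.
\end{enumerate}}

\head{Corollary 3.} {\it Let $n\ge2\cdot10^6$. Every proper subgroup of $\SAut(F_n)$ has index at least $2^n-1$. Equality holds exactly for the stabilizers of the lines and of the hyperplanes of $H_1(F_n;\FF_2)$.}

\head{Remark.} Theorem 1 gives the same statement for $\Out(F_n)$, by taking preimages. We have not optimized the constants. The exponent in Theorem 2 has the right order of magnitude, because the kernel of $\Aut(F_n)\to\GL_n(\FF_2)$ has index less than $2^{n^2}$ and fails property 3. We prove nothing about subgroups of larger index.

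\para
We first prove Theorem 2, by counting and by taking commutators of automorphisms with small overlap, in the spirit of Bochert's argument for symmetric groups. We then deduce Theorem 1 by a general position argument. It is modelled on the stability theory of $K_2$ (compare \cite{vdK}) and on the use of redundant generators in \cite{Putman}. Until the proof of Corollary 3, the data $\ell$, $n$, $H$ are as in Theorem 2.

\para
A {\it Nielsen move} replaces a letter $p$ by $p^{-1}$ or by $pp'$, where $p'$ is another letter. Any two bases are joined by such moves. For a subset $T$ of a basis, $F(T)$ is the subgroup generated by $T$. We embed $\Aut(F(T))$ in $\Aut(F)$ by fixing the other letters. The following elementary facts about a normal subgroup $V$ of $F(T)$ of index at most $2^\ell$ will be used freely.
\begin{itemize}
\item At most $\ell$ letters of $T$ suffice to generate $F(T)/V$. Among any $\ell+1$ letters there is one, $a$, such that $\gamma a\in V$ for some word $\gamma$ in the other $\ell$.
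\item If $S\subset T$ generates $F(T)/V$, then $V$ is generated by the subgroups $V\cap F(S\cup\{w\})$, $w\in T$ (Schreier).
\item For $T'\subset T$, the subgroup $V\cap F(T')$ is a free factor of $V$ (Kurosh).
\end{itemize}

\para
For disjoint subsets $J,S$ of a basis, let $U(J,S)\simeq F(S)^J$ be the group of automorphisms that send each $y\in J$ to $yu_y$, with $u_y\in F(S)$, and fix the other letters. We call $u_y$ the {\it $y$-multiplier}. Suppose that $h\in H\cap U(J,M)$ has multipliers $v_y$, that $g\in H\cap U(J',T)$, and that $J$ is disjoint from $J'\cup T$. Then
\begin{equation}\label{comm}
h^{-1}ghg^{-1}\in H\cap U(J,M\cup T)\quad\text{has multipliers}\quad v_y^{-1}g(v_y)\,.
\end{equation}
We say that $J$ {\it absorbs} a letter $y\notin J\cup S$ {\it over} $S$ if the $y$-multipliers of the elements of $H\cap U(J\cup\{y\},S)$ form a subgroup of index at most $2^\ell$ in $F(S)$.

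\head{Lemma 4.} {\it Let $S$ and $Y$ be disjoint subsets of a basis. Start with $J=\emptyset$, run through $Y$ in any order, and insert a letter into $J$ whenever the current $J$ does not absorb it over $S$. At the end $|J|<\ell$, and $J$ absorbs every letter of $Y\setminus J$ over $S$.}

\head{Proof.} Each insertion multiplies the index of $H\cap U(J,S)$ in $U(J,S)$ by more than $2^\ell$, and this index never exceeds $2^{\ell^2}$. Enlarging $J$ preserves absorption. \qed

\para
Set $L_T=H\cap\Aut(F(T))$. The first step of the next proof is the method of random subproducts of \cite{BCFLS}.

\head{Lemma 5.} {\it Let $|T|\ge8\ell$, and let $K\le F(T)$ be an $L_T$-invariant subgroup of index at most $2^{2\ell}$. Then the normal core of $K$ has index at most $2^\ell$.}

\head{Proof.} Let $F(T)$ act on the right on $\Omega=K\backslash F(T)$. We first change the basis $T$ of $F(T)$ so that a set $S$ of at most $5\ell$ letters acts transitively. Start with $S=\emptyset$. Suppose that $F(S)$ has $\nu>1$ orbits, and let $y,z_1,\dots,z_r$ be the letters of $T\setminus S$. Put $y'=yz_1^{\varepsilon_1}\cdots z_r^{\varepsilon_r}$, with independent uniform $\varepsilon_i\in\{0,1\}$.

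A given orbit $O$ is preserved by $y'$ with probability at most $1/2$. Indeed, if some $z_i$ does not preserve $O$, condition on all exponents except that of the last such $z_i$. Otherwise $y$ does not preserve $O$, and neither does $y'$. So some $y'$ fails to preserve at least half of the orbits. Replace $y$ by this $y'$ and add it to $S$. At most $3\nu/4$ orbits remain. Since $(3/4)^5<1/4$, the process stops within $5\ell$ steps.

Now let $J\subset T\setminus S$ have $\ell$ elements, and let $h\in L_T\cap U(J,T\setminus J)$. The permutation $Kw\mapsto Kh(w)$ of $\Omega$ fixes the base point and commutes with $F(S)$, so it is trivial. Hence all multipliers of $h$ act trivially on $\Omega$. Comparing indices, we see that the image of $F(T\setminus J)$ in ${\rm Sym}(\Omega)$ has order at most $(2^{\ell^2})^{1/\ell}=2^\ell$. In particular it is generated by a set $S'$ of at most $\ell$ letters. Apply the same bound to a set $J'$ of $\ell$ letters disjoint from $S\cup J\cup S'$. The image of $F(T\setminus J')$ is then the image of the whole of $F(T)$. \qed

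\para
Apply Lemma 5 to the intersection of two invariant subgroups of index at most $2^\ell$. It follows that, for $|T|\ge8\ell$, there is a smallest $L_T$-invariant subgroup $R_T$ of index at most $2^\ell$ in $F(T)$, and that $R_T$ is normal. The subgroup of $y$-multipliers of $H\cap U(J\cup\{y\},T)$ is $L_T$-invariant. Therefore, {\it if $J$ absorbs $y$ over $T$, then every element of $R_T$ is the $y$-multiplier of an element of $H\cap U(J\cup\{y\},T)$.}

\head{Lemma 6.} {\it Let $S\subset T$ with $|T|\ge8\ell$, and let $M$ be a set of at least $12\ell$ letters disjoint from $T$. Then $R_T\cap F(S)\subset R_{S\cup M}$.}

\head{Proof.} Take disjoint $M_1,M_2\subset M$ with $9\ell$ and $3\ell$ letters. By Lemma 4, choose $J'\subset M_1$ absorbing each letter of $M_0=M_1\setminus J'$ over $T$. Then choose $J\subset M_2$ absorbing each letter of $M_2\setminus J$ over $M_0$. Pick $a\in M_0$ and $\gamma\in F(M_0\setminus\{a\})$ with $\gamma a\in R_{M_0}$. Pick also $y\in M_2\setminus J$ and a word $\gamma'$ in the other letters of $M_2\setminus J$ with $\gamma'y\in R_{S\cup M}$.

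Let $u\in R_T\cap F(S)$. There is $g\in H\cap U(J'\cup\{a\},T)$ with $g(a)=au$, and there is $h\in H\cap U(J\cup\{y\},M_0)$ with $h(y)=y\gamma a$. Since $g$ fixes $M_0\setminus\{a\}$, the commutator (\ref{comm}) has its multipliers in $F(M_0\cup S)$, so it belongs to $L_{S\cup M}$. It sends $\gamma'y$ to $\gamma'yu$. Hence $u\in R_{S\cup M}$. \qed

\head{Proposition 7.} {\it There is an $H$-invariant normal subgroup $R$ of $F$, of index at most $2^\ell$, such that
\[
R\cap F(S)=R_{S\cup M}\cap F(S)
\]
for all disjoint subsets $S,M$ of any basis with $|S|\le20\ell$ and $|M|=12\ell$.}

\head{Proof.} Fix a basis $\w$. For $|S|\le30\ell$, put $R(S)=R_{S\cup M}\cap F(S)$, where $M$ is disjoint from $S$ and $12\ell\le|M|\le50\ell$. This does not depend on $M$: compare two choices with a third one disjoint from both, using Lemma 6. Consequently $R(S)=R(S')\cap F(S)$ for $S\subset S'$.

Build a set $S_0$ by adding letters as long as this increases the order of $F(S_0)/R(S_0)$. The order at least doubles each time, so $|S_0|\le\ell$. Each letter $y$ is then congruent modulo $R(S_0\cup\{y\})$ to a word in $S_0$. These words define a homomorphism $F\to F(S_0)/R(S_0)$, whose kernel we call $R^{\w}$. We have $R^{\w}\cap F(S)=R(S)$ when $S\supset S_0$ and $|S|\le30\ell$, and hence whenever $|S|\le20\ell$.

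Let $\w'$ be obtained from $\w$ by a Nielsen move involving the letters $p,p'$. If $S$ contains $p$ and $p'$, the move changes neither $F(S)$ nor $L_{S\cup M}$. So $R^{\w}$ and $R^{\w'}$ have the same intersection with $F(S)$ for all such $S$ with $|S|\le\ell+3$. Both groups are generated by these intersections, so they are equal. Thus $R=R^{\w}$ does not depend on $\w$. For $h\in H$ the construction gives $h(R^{\w})=R^{h\w}$, so $H$ preserves $R$. \qed

\para
We fix this subgroup $R$, and write $\rho:F\to G=F/R$ for the projection.

\head{Proposition 8.} {\it $H$ contains every transvection whose multiplier lies in $[R,R]$.}

\head{Proof.} Let $t$ be a letter of a basis $\w$. Let $S$ be a set of at most $\ell+2$ other letters, and let $u,u'\in R\cap F(S)$. It suffices to treat the multiplier $[u,u']$. Indeed, replacing $t$ by $tb$, with $b\in F(\w\setminus\{t\})$, then gives the multiplier $b[u,u']b^{-1}$, and such elements generate $[R,R]\cap F(\w\setminus\{t\})$.

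Choose further letters $z_1,\dots,z_r$, with $r=4\ell+1$, and further sets $M$ and $E$ of $8\ell$ and $12\ell$ letters, all disjoint. Let $\w'$ be obtained from $\w$ by replacing $t$ with $t'=tz_1^{-1}\cdots z_r^{-1}$.

In either basis, examine $z_r,z_{r-1},\dots,z_1$ in this order, starting with empty sets $J_1,J_2$. If $J_1$ does not absorb $z_i$ over $M$, insert $z_i$ into $J_1$. If $J_1$ does but $J_2$ does not, insert it into $J_2$. Otherwise call $z_i$ {\it good}. As in Lemma 4, fewer than $2\ell$ letters are inserted. So some $z_i$ is good for both bases. In each basis it is absorbed over $M$ by two disjoint sets $J_1,J_2\subset\{z_{i+1},\dots,z_r\}$.

Put $S'=S\cup\{z_1,\dots,z_{i-1}\}$ and $T=S'\cup E$, and work in either basis. Choose $J'\subset M$ absorbing each letter of $M\setminus J'$ over $T$. Choose $a\in M\setminus J'$ and a word $\gamma$ in the other letters of $M\setminus J'$ with $\gamma a\in R_M$. Every $v\in R\cap F(S')$ lies in $R_T$, so some $g\in H\cap U(J'\cup\{a\},T)$ sends $\gamma a$ to $\gamma av$. By (\ref{comm}), for $j=1,2$, the group $H\cap U(J_j\cup\{z_i\},M\cup T)$ contains an element with $z_i$-multiplier $v$. As $J_1$ and $J_2$ are disjoint, taking a commutator shows that $H$ contains the transvection of $z_i$ with multiplier $[v,v']$, for all $v,v'\in R\cap F(S')$.

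Let $c=z_{i-1}\cdots z_1$, and let $h,h'\in H$ be the transvections of $z_i$ with multiplier $c[u,u']c^{-1}$ in the bases $\w$ and $\w'$. Since $t=t'z_r\cdots z_1$, we have $h'(t)=t[u,u']$. So $h^{-1}h'$ is the required transvection of $t$. \qed

\head{Proof of Theorem 2.} Properties 1 and 2 are Propositions 7 and 8. For property 3, start with a basis in which a set $S_0$ of at most $\ell$ letters generates $G$ and all other letters lie in $R$. Take disjoint sets $Z,E,M_1$ of $3\ell$, $12\ell$ and $9\ell$ letters outside $S_0$. Put $T=Z\cup E$, so that $Z\subset R_T$. Choose $J'\subset M_1$ absorbing each letter of $M=M_1\setminus J'$ over $T$. By Lemma 4, split the letters outside $S_0\cup T\cup M_1$ as $J\sqcup Y$, where $|J|<\ell$ and $J$ absorbs each letter of $Y$ over $M$. At most $26\ell$ letters lie outside $Y$.

Pick $a\in M$ and $\gamma\in F(M\setminus\{a\})$ with $\gamma a\in R_M$. For each $y\in Y$, fix an element of $H\cap U(J\cup\{y\},M)$ with $y$-multiplier $\gamma a$. For $j\in J$, let $k_j(y)$ be the exponent sum of $a$ in its $j$-multiplier. Given $z\in Z$, apply (\ref{comm}) with an element $g\in H\cap U(J'\cup\{a\},T)$ such that $g(a)=az$. All letters of $M\cup Z$ lie in $R$. So, after a correction by Proposition 8, we find in $H$ the automorphism
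\[
h_{y,z}:\quad y\mapsto yz\,,\qquad j\mapsto jz^{k_j(y)}\quad(j\in J)\,,
\]
which fixes the other letters.

Now replace each $j\in J$ by $j'=j\prod_{y\in Y}y^{-k_j(y)}$, the product being taken in a fixed order. Then $h_{y,z}(j')=j'\kappa_j$, where $\kappa_j$ lies in the commutator subgroup of $F(Y\cup\{z\})$, and hence in $[R,R]$. By Proposition 8 again, $H$ contains the transvection of $y$ with multiplier $z$ in the new basis.

Fix $y\in Y$, and let $K_y$ be the group of multipliers of those transvections of $y$, in the new basis, that lie in $H$. We have shown that $Z\subset K_y$. Let $w\ne y$ be a letter, put $S=S_0\cup\{w\}$, and let $u\in R\cap F(S)$. Form $T'$ by adding to $S$ a set of $12\ell$ letters outside $Z\cup\{y\}$. By Lemma 4, some $z\in Z\setminus S$ is absorbed over $T'$ by a subset $J''$ of $Z\setminus S$. So there is $g\in H\cap U(J''\cup\{z\},T')$ with $g(z)=zu$. This $g$ fixes $y$ and preserves the subgroup generated by the other letters, so it preserves $K_y$. Hence $u\in K_y$. Such elements $u$ generate the intersection of $R$ with that subgroup. We take the letters of $Y$ as the $y_j$ and the remaining letters as the $x_i$. \qed

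\para
We turn to Theorem 1. Let $\x=\{x_1,\dots,x_m,y_1,\dots,y_k\}$ be the basis just constructed. Set
\[
e=3\cdot[\Aut(F):H]!\,,\qquad R'=[R,R]R^e\,.
\]
The $e$-th power of every automorphism lies in $H$. Let $\KK$ be the group generated by all transvections, in all bases, with multiplier in $R'$. By Proposition 8, $\KK\subset H$. The group $\KK$ is normal in the stabilizer of $R$ and acts trivially on $F/R'$. It also contains the left multiplications of a letter by elements of $R'$ written in the other letters, since these are transvections of the inverse letter.

For a letter $a$ and a word $u$ in the other letters, let $\theta_a(u)$ send $a$ to $uau^{-1}$ and fix the other letters.

\head{Lemma 9.} {\it Let $a,b\in R$ be distinct letters of a basis, and let $r\in R$ and $\gamma$ be words in the remaining letters. Then, modulo $\KK$,
\[
\theta_a(r)\equiv\theta_b(r)\quad\text{and}\quad\theta_a(\gamma r\gamma^{-1})\equiv\theta_a(r)\,.
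\]}

\head{Proof.} For a basis $\{u,v\}$ of $\langle a,b\rangle$, let $d_u^v$ conjugate $u$ by $r$ and fix $v$ and the remaining letters. Modulo $\KK$, the map $d_u^v$ does not change when $v$ is inverted or multiplied on either side by $u^{\pm1}$. For example, $d_u^{vu}$ sends $v$ to $v\,(uru^{-1}r^{-1})$. Put $c=ab$. The map that conjugates both $a$ and $b$ by $r$ equals each of the commuting products
\[
d_a^b\,d_b^a=d_c^b\,d_b^c=d_c^a\,d_a^c\,.
\]
Since $d_b^a\equiv d_b^c$ and $d_a^b\equiv d_a^c$, we get $d_a^b\equiv d_c^b\equiv d_c^a\equiv d_b^a$. This is the first relation.

Applied in the basis where $a$ is replaced by $\gamma a\gamma^{-1}$, the first relation gives $\theta_a(r)\equiv\theta_b(\gamma r\gamma^{-1})$. The second relation follows. \qed

\para
Call a {\it lift} an $m$-tuple that is part of a basis of $F$ and is congruent to $(x_1,\dots,x_m)$ modulo $R'$. A {\it class} is a $\KK$-orbit of lifts. Our aim is to attach a class to every basis, and to show that it does not depend on the basis.

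Let $\Lambda=(\Z/e\Z)[G]$. For a letter $w$ of a basis $\w$, the {\it label} of $w$ is the column of Fox derivatives $(\partial x_i/\partial w)_{1\le i\le m}$, evaluated in $\Lambda$. It depends only on the $x_i$ modulo $R'$. By the chain rule, the $m\times n$ matrix of labels is right invertible. Suppose that $y\in R$ is another letter, and that $\gamma$ is a word in the letters other than $w$ and $y$. Then the replacement
\begin{equation}\label{move}
w\ \longmapsto\ w\,\gamma y^{\pm1}\gamma^{-1}
\end{equation}
adds $\mp(\text{label of }w)\,\rho(w\gamma)$ to the label of $y$ and changes no other label.

A {\it pivot} of $\w$ is a tuple $t=(t_1,\dots,t_m)$ of letters lying in $R$ whose labels form the identity matrix. Let $F_t$ be the subgroup generated by the other letters; it maps onto $G$. The module $R/R'$ is the direct sum of the image of $R\cap F_t$ and the free $\Lambda$-module on the $t_i$. Therefore
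\[
x_i\equiv t_iW_i\pmod{R'}\,,\qquad W_i\in F_t\,,
\]
with $W_i$ unique modulo $R'\cap F_t$. So $(t_iW_i)_i$ is a lift, and its class $\Phi(\w,t)$ is well defined.

\head{Lemma 10.} {\it The following operations take a pivot to a pivot and do not change $\Phi(\w,t)$:
\begin{itemize}
\item[(a)] replacing the letters outside $t$ by another basis of $F_t$;
\item[(b)] replacing each $t_i$ by $a_it_ib_i$, with $a_i,b_i\in R\cap F_t$;
\item[(c)] applying an element of $\KK$ to $\w$ and $t$.
\end{itemize}
Moreover, two disjoint pivots of the same basis define the same class.}

\head{Proof.} The derivatives with respect to the $t_i$ are unchanged by (a) and (b), and $\KK$ acts trivially on $F/R'$. The assertions on (a), on (c), and on the right multiplications in (b) follow at once.

For left multiplications, it suffices to replace one $t_i$ by $rt_i$, where $r$ runs through generators of $R\cap F_t$. By (a) and Schreier's description, we may assume that some letter $s\in R$ of $F_t$ does not occur in $r$. By Lemma 9, $\theta_{t_i}(r)\theta_s(r)^{-1}\in\KK$. This automorphism takes $(t_jW_j)_j$ to a lift whose $i$-th entry lies in $rt_iF_t$ and whose other entries lie in $t_jF_t$. That lift represents the class of the new pivot.

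Finally, let $t,t'$ be disjoint pivots. Then $x_i\equiv t_it'_iW_i$, with $W_i$ a word in the remaining letters. By (b) with $a_i=t'_i$, the class $\Phi(\w,t)$ is represented by $(t'_it_iW_i)_i$. This lift also represents $\Phi(\w,t')$. \qed

\para
Put $q=2\ell+3m\le80\ell$. A {\it block} of $\w$ is a set $Q$ of at least $q$ letters with $\rho(F(Q))=G$. The group $F(Q)$ has a basis consisting of two disjoint sets that each generate $G$, together with at least $3m$ {\it spare} letters lying in $R$. In such a basis, the replacements (\ref{move}) allow us to add any right $\Lambda$-multiple of the label of a letter to the label of a different spare letter.

The finite ring $M_m(\Lambda)$ has stable rank one \cite{Bass}. So, if a matrix $(A_1\,|\,A_2)$ is right invertible and $A_1$ is square of size $m$, then $A_1+A_2B$ is invertible for some $B$. We use this as follows.
\begin{itemize}
\item[$(*)$] Let $s,t$ be disjoint $m$-tuples of spare letters, contained in a set of letters whose labels form a right invertible matrix. By replacements (\ref{move}) of letters in that set, we can first make the labels of $s$ invertible, and then make $t$ a pivot. Only the labels of $s$ and $t$ change.
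\end{itemize}
A {\it $Q$-variant} of $\w$ is obtained by replacing each letter $p\notin Q$ by $a_ppb_p$, with $a_p,b_p\in R\cap F(Q)$, and replacing $Q$ by any basis of $F(Q)$. Let $\Phi(\w,Q)$ be the set of classes defined by the pivots of $Q$-variants that lie in $F(Q)$.

\head{Lemma 11.} {\it Let $Q$ be a block of $\w$.
\begin{enumerate}
\item $\Phi(\w,Q)$ is not empty, and $\Phi(\w,Q)\subset\Phi(\w,Q^+)$ whenever $Q\subset Q^+\subset\w$.
\item $\Phi(\w,Q)$ is unchanged by Nielsen moves among the letters outside $Q$.
\item If $\w$ has a block disjoint from $Q$, then $\Phi(\w,Q)$ has exactly one element.
\end{enumerate}}

\head{Proof.} For 1, apply $(*)$ to the set of all letters, and note that a $Q$-variant is a $Q^+$-variant.

For 2, perform the move on the corresponding letters of a variant. By Lemma 10(a), this preserves a pivot in $F(Q)$ and its class. For an inversion, the result is a variant of the moved basis. For $p\mapsto pp'$, the new letter is
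\[
a_pp\,b_pa_{p'}\,p'b_{p'}=a_p\,pp'\,\big(p'^{-1}b_pa_{p'}p'\big)\,b_{p'}\,.
\]
Choose $\gamma\in F(Q)$ with $\rho(\gamma)=\rho(p')$, and replace $p'$ by $\gamma$ inside the parentheses. This multiplies the letter on the right by an element of $[R,R]$ written in the other letters, so Lemma 10(c) applies. The result is a variant of the moved basis, with the same pivot and the same class. The inverse move is a product of Nielsen moves, which gives 2. Note that this procedure alters only the letters involved in the move.

For 3, let $Q'$ be a block disjoint from $Q$. The corresponding letters form a block in every $Q$-variant. We proceed in two steps.

\head{Step 1:} {\it the letters outside $F(Q)$ are fixed.} Suppose that $\w$ and $\tilde\w$ differ only in their bases $Q$ and $\tilde Q$ of $F(Q)$, and that they have pivots $t\subset Q$ and $\tilde t\subset\tilde Q$. By Lemma 10(a), we may assume that $Q'$ contains an $m$-tuple $t'$ of spare letters. The labels of $t$ form the identity matrix. So we can make $t'$ a pivot by multiplying the $t_i$ on the right by elements of $R\cap F(Q')$. Call the resulting basis $\w_1$. By Lemma 10, $\Phi(\w,t)=\Phi(\w_1,t')$.

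The basis $\w_1$ is a $Q'$-variant of $\w$ in which only letters of $Q$ are altered. Pass from $Q$ to $\tilde Q$ by Nielsen moves, and apply the procedure in the proof of 2 to the block $Q'$. We obtain a $Q'$-variant $\w_2$ of $\tilde\w$, in which only letters of $\tilde Q$ are altered, such that $t'$ is a pivot and $\Phi(\w_2,t')=\Phi(\w_1,t')$. By Lemma 10(a) and (b), the letters of $\w_2$ corresponding to $\tilde t$ form a pivot with class $\Phi(\tilde\w,\tilde t)$. This pivot is disjoint from $t'$. Hence $\Phi(\tilde\w,\tilde t)=\Phi(\w,t)$.

\head{Step 2:} {\it the general case.} Consider two variants, each with a pivot in $F(Q)$. We may call the first one $\w$ and write the letters of the second one, $\tilde\w$, outside $F(Q)$ as $a_ppb_p$. By Step 1, we are free to choose the basis of $F(Q)$ and the pivots in it. For both variants, the labels of any basis of $F(Q)$ form a right invertible matrix.

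Take disjoint $m$-tuples $s,t,t'$ of spare letters. Apply $(*)$ inside $Q$, first to $(s,t)$ for $\w$, and then to $(s,t')$ for $\tilde\w$. We obtain a basis of $F(Q)$, still denoted by $Q$, in which $t$ is a pivot of $\w$ and $t'$ is a pivot of $\tilde\w$. Modulo $[R,R]$, write $a_p\equiv a'_pa''_p$ and $b_p\equiv b''_pb'_p$, where
\[
a'_p,b'_p\in R\cap F(Q\setminus t')\,,\qquad a''_p,b''_p\in R\cap F(Q\setminus t)\,.
\]
Let $\w_1$ be the variant with letters $a''_ppb''_p$. By Lemma 10(a), $t$ is a pivot of $\w_1$ with class $\Phi(\w,t)$. By Lemma 10(a) and (c), $t'$ is a pivot of $\w_1$ with class $\Phi(\tilde\w,t')$. The two pivots are disjoint, so the classes agree. \qed

\head{Proposition 12.} {\it If $\varphi\in\Aut(F)$ acts trivially on $F/R'$, then there is $\mu\in\KK$ such that $\mu^{-1}\varphi$ fixes $x_1,\dots,x_m$.}

\head{Proof.} To {\it prepare} a basis $\w$, choose a set $S$ of at most $\ell+2$ letters generating $G$, and two disjoint sets $Q,Q'$ of $q$ letters outside $S$. Then multiply the letters of $Q\cup Q'$ on the right by words in $S$, so that both sets become blocks. For the resulting basis $\w^*$, let $\Phi(\w)$ be the unique element of $\Phi(\w^*,Q)$.

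This class does not depend on the preparation. Consider two preparations, with sets $S,Q,Q'$ and $\tilde S,\tilde Q,\tilde Q'$. Suppose first that the letters altered by either one avoid all three sets of the other. Perform both, obtaining a basis $\w^{**}$. By parts 1 and 2 of Lemma 11, both classes belong to $\Phi(\w^{**},Q\cup\tilde Q)$. This set has one element, because $Q'$ is a disjoint block. Two arbitrary preparations are linked through two intermediate ones, which use $S$ and $\tilde S$ respectively and alter fresh letters. There is room for this, since $2(\ell+2)+8q\le n$.

Given a Nielsen move, choose $S$ containing the letters involved. The move does not change $F(S)$, so the same prepared blocks serve for both bases. By part 2 of Lemma 11, it does not change $\Phi(\w)$. Thus $\Phi(\w)$ is the same for all bases.

Prepare $\x$ with $S$ among the $x_i$ and $Q,Q'$ among the $y_j$. Choose spare letters $t_1,\dots,t_m$ in $F(Q)$, and replace each $x_i$ by $t_i^{-1}x_i$. In this variant $t$ is a pivot, and it shows that $\Phi(\x)$ is the class of $(x_i)_i$. Since $\varphi$ acts trivially on $F/R'$, transporting this computation by $\varphi$ shows that $\Phi(\varphi\x)$ is the class of $(\varphi(x_i))_i$. So these two lifts lie in the same $\KK$-orbit. \qed

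\para
One more invariant is needed, the determinant of the Magnus representation (see \cite{Satoh} for the resulting cohomology class). Put $F'=[F,F]F^e$ and $F''=[F',F'](F')^e$. Let $\delta(\varphi)$ be the determinant of the Fox Jacobian of $\varphi$ in the basis $\x$, evaluated in the commutative ring $(\Z/e\Z)[F/F']$. The chain rule gives
\[
\delta(\varphi\psi)=\delta(\varphi)\cdot\varphi(\delta(\psi))\,.
\]
In the basis $\x$, transvections have $\delta=1$, the map $\theta_w(u)$ has $\delta=u$, and the inversion of a letter $w$ has $\delta=-w^{-1}$. Each generator of $\KK$ is conjugate to a transvection in the basis $\x$ that acts trivially on $F/F'$. So $\delta=1$ on $\KK$. Also $\delta(\varphi)=1$ if $\varphi$ acts trivially on $F/F''$.

\head{Proof of Theorem 1.} There is nothing to prove for $n<1000$. Otherwise take $\ell=\lfloor n/1000\rfloor$. We show that
\begin{equation}\label{level}
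\text{if $\varphi$ acts trivially on $F/R'$ and $\delta(\varphi)=1$, then $\varphi\in H$.}
\end{equation}
This suffices, because $R'\cap F''$ contains a characteristic subgroup of finite index. By Proposition 12, we may assume that $\varphi$ fixes $X=\{x_1,\dots,x_m\}$ pointwise.

Write $\theta_j=\theta_{y_j}$, and let $\iota_j$ be the inversion of $y_j$. Let $\EE$ be generated by $\KK$ and the transvections of the $y_j$ with multipliers in $R$. By Theorem 2, $\EE\subset H$. Moreover $\delta=1$ on $\EE$. Let $\Gamma$ be generated by $\EE$, the $\iota_j$, and the $\theta_j(\gamma)$ with $\gamma\in F(X)$.

\head{Step 1:} $\varphi\in\Gamma$. The basis $\varphi\x$ is obtained from $\x$ by Nielsen moves that do not alter the letters of $X$ (see \cite[I.2]{LS} or \cite{Wade}). At each stage, replace every letter $w\notin X$ by $w^\circ=w\gamma_w^{-1}\in R$, with $\gamma_w\in F(X)$. A different choice of $\gamma_w$ multiplies $w^\circ$ on the right by an element of $R\cap F(X)$. With suitable choices,
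\[
(ww')^\circ=w^\circ\,\gamma_w(w')^\circ\gamma_w^{-1}\,,\qquad(wx_i)^\circ=w^\circ\,,\qquad(w^{-1})^\circ=\gamma_w^{-1}(w^\circ)^{-1}\gamma_w\,.
\]
All these changes are given by generators of $\Gamma$. The letters outside $X$ lie in $R$ both in $\x$ and in $\varphi\x$, so $\varphi\in\Gamma$.

\head{Step 2:} {\it conjugations by elements of $R$.} Take free generators of $R$ consisting of a basis of $R\cap F(X)$ and of conjugates of the $y_j$ by words in $X$. For such a generator $r$, let $d(r)$ be $\theta_j(r)$ modulo $\KK$, for any $y_j$ not occurring in $r$. By Lemma 9 this does not depend on $j$. Any two of these elements commute, as one sees by using the same $j$ for both. So $d$ extends to a homomorphism on $R$, and $d(r)\equiv\theta_j(r)$ whenever $y_j$ does not occur in $r$. The homomorphism $d$ kills $R^e$, and by Lemma 9 it kills $[R,F]$.

Let $\DD\supset\KK$ be the preimage of $d(R)$. Modulo $\KK$, the group $\Gamma$ is generated by elements $g$ that involve at most two of the $y_j$. For such a $g$ and a free generator $r$, choose $y_j$ involved in neither. Then $g\theta_j(r)g^{-1}=\theta_j(g(r))$. So $\Gamma$ normalizes $\DD$, and $\EE\DD$ is a group. It contains the left multiplications of the $y_j$ by elements of $R$ written in the other letters. Hence it is normalized by the $\iota_j$ and by the $\theta_j(\gamma)$, $\gamma\in F(X)$.

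\head{Step 3:} {\it the remaining generators.} Let $u=y_i$ and $v=y_j$ be distinct, and let $a\in F(X)$. Three right multiplications give
\[
(u,v)\to(ua^{-1}va,\ v)\to(ua^{-1}va,\ au^{-1}a^{-1})\to(ua^{-1}vau^{-1},\ au^{-1}a^{-1})\,.
\]
So $\EE$ contains $\theta_j(aua^{-1})\,\pi_a$, where $\pi_a$ sends $u$ to $a^{-1}va$ and $v$ to $au^{-1}a^{-1}$. By Lemma 9, it contains $\theta_j(u)\,\pi_a$. Therefore
\[
\theta_i(a^{-1})\theta_j(a)=\pi_1^{-1}\pi_a\in\EE\,,\qquad\iota_i\iota_j=\pi_1^2\in\EE\DD\,.
\]
Taking the commutator of $\theta_1(a^{-1})\theta_2(a)$ and $\theta_1(b^{-1})\theta_3(b)$, we also see that $\theta_1(\kappa)\in\EE$ for every $\kappa\in[F(X),F(X)]$.

\head{Step 4:} {\it conclusion.} By the three previous steps,
\[
\varphi=\varepsilon\,\eta\,\theta_1(\gamma)\,\iota_1^s\,,
\]
where $\varepsilon\in\EE$, the element $\eta\in\DD$ represents some $d(r)$, $\gamma\in F(X)$, and $s\in\{0,1\}$. Modulo $[R,F]$, write $r=r_0\prod_jy_j^{n_j}$ with $r_0\in R\cap F(X)$. We have $\delta(\varphi)=\delta(\varepsilon)=1$, and $-1\ne1$ modulo $e$. It follows that $s=0$ and $r\gamma\in F'$. Thus $e$ divides every $n_j$, and $\gamma r_0\in[F(X),F(X)]F(X)^e$. Modulo $\KK$,
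\[
\eta\,\theta_1(\gamma)\equiv\theta_1(r_0)\theta_1(\gamma)=\theta_1(\gamma r_0)\,.
\]
This element lies in $H$, by Step 3 and because $H$ contains all $e$-th powers. This proves (\ref{level}). \qed

\head{Proof of Corollary 3.} Let $H$ be a proper subgroup of $\SAut(F)$ of index at most $2^n$, and put $\ell=\lfloor n/1000\rfloor$. The index of $H$ in $\Aut(F)$ is at most $2^{n+1}\le2^{\ell^2}$, so all of the above applies.

\head{Case 1:} $R\ne F$. Fix at most $\ell$ letters generating $G$. By transvections, the images of the other letters in $G$ can be changed arbitrarily, and different choices give different kernels. So the $\SAut(F)$-orbit of $R$ has at least $|G|^{n-\ell}$ elements. Since $H$ preserves $R$ and $3^{n-\ell}>2^n$, we have $|G|=2$. Then $H$ lies in the stabilizer of a hyperplane of $H_1(F;\FF_2)$. That stabilizer has index $2^n-1$, so it equals $H$.

\head{Case 2:} $R=F$. On $\SAut(F)$ the map $\delta$ takes its values in $F/F'=(\Z/e\Z)^n$. Together with the action on $F/F'$, it defines a surjective homomorphism
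\[
\SAut(F)\longrightarrow(\Z/e\Z)^n\rtimes\SL_n(\Z/e\Z)\,.
\]
By (\ref{level}), its kernel lies in $H$. Suppose that $H$ maps onto $\SL_n(\Z/e\Z)$. Then the translations in the image of $H$ form a proper invariant subgroup of $(\Z/e\Z)^n$. So the index of $H$ is $c^n$ for some integer $c\ge2$.

Otherwise $H$ has a proper image in $\SL_n(\FF_p)$ for some prime $p$ dividing $e$. Here we use that, for $n\ge5$, a subgroup of $\SL_n(\Z/p^j\Z)$ mapping onto $\SL_n(\FF_p)$ is the whole group \cite{Vasiu}, and that these groups have non-isomorphic simple quotients for different $p$. For $n\ge5$, a proper subgroup of $\SL_n(\FF_p)$ has index at least $(p^n-1)/(p-1)$, with equality only for the stabilizers of lines and hyperplanes \cite[\S5.2]{KL}. So $p=2$, and $H$ is the preimage of such a stabilizer. \qed

\begin{thebibliography}{99}

\bibitem{Asada} M. Asada, {\it The faithfulness of the monodromy representations associated with certain families of algebraic curves}, J. Pure Appl. Algebra 159 (2001).

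\bibitem{BCFLS} L. Babai, G. Cooperman, L. Finkelstein, E. Luks, \'A. Seress, {\it Fast Monte Carlo algorithms for permutation groups}, J. Comput. System Sci. 50 (1995).

\bibitem{Bass} H. Bass, {\it $K$-theory and stable algebra}, Publ. Math. IH\'ES 22 (1964).

\bibitem{BKP} B. Baumeister, D. Kielak, E. Pierro, {\it On the smallest non-abelian quotient of $\Aut(F_n)$}, Proc. London Math. Soc. 118 (2019).

\bibitem{BL} D. E.-C. Ben-Ezra, A. Lubotzky, {\it The congruence subgroup problem for low rank free and free metabelian groups}, J. Algebra 500 (2018).

\bibitem{BGP} A. J. Berrick, V. Gebhardt, L. Paris, {\it Finite index subgroups of mapping class groups}, Proc. London Math. Soc. 108 (2014).

\bibitem{BER} K.-U. Bux, M. Ershov, A. Rapinchuk, {\it The congruence subgroup property for $\Aut\,F_2$: a group-theoretic proof of Asada's theorem}, Groups Geom. Dyn. 5 (2011).

\bibitem{vdK} W. van der Kallen, {\it Another presentation for Steinberg groups}, Indag. Math. 39 (1977).

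\bibitem{KL} P. Kleidman, M. Liebeck, {\it The subgroup structure of the finite classical groups}, Cambridge University Press, 1990.

\bibitem{LS} R. Lyndon, P. Schupp, {\it Combinatorial group theory}, Springer, 1977.

\bibitem{Paris} L. Paris, {\it Small index subgroups of the mapping class group}, arXiv:0712.2153.

\bibitem{Putman} A. Putman, {\it Partial Torelli groups and homological stability}, arXiv:1901.06624.

\bibitem{Satoh} T. Satoh, {\it Twisted first homology groups of the automorphism group of a free group}, J. Pure Appl. Algebra 204 (2006).

\bibitem{Vasiu} A. Vasiu, {\it Surjectivity criteria for $p$-adic representations, I}, Pacific J. Math. 209 (2003).

\bibitem{Wade} R. Wade, {\it Folding free-group automorphisms}, Q. J. Math. 65 (2014).

\end{thebibliography}

\end{document}
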